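\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{geometry}

\def\C{{\mathbb C}}
\def\P{{\mathbb P}}
\def\Ok{{\mathcal O}}
\def\L{{\mathcal L}}
\def\m{{\mathfrak m}}
\def\w{\wedge}
\def\dbar{\bar\partial}
\def\ev{{\rm ev}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\title{A global Brian\c con-Skoda theorem for the de Rham complex}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove an effective de Rham theorem for arbitrary algebraic subvarieties
of $\C^n$, with singly exponential degree bounds and a loss of vanishing
order that depends only on $n$. It implies that all Betti numbers of a
complex variety can be computed in singly exponential time and in
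polynomial space. We also prove Dimca's conjecture on the pole order of
primitives of rational forms.
\end{abstract}

\maketitle

\section{Introduction}

Let $D$ be a hypersurface in $\P^n$. By Grothendieck's theorem, \cite{Gro},
the cohomology of $\P^n\setminus D$ is the space of closed rational forms
with poles on $D$, modulo the exact ones. Let us say that a $k$-form has
{\it pole order at most $q$} if it is a section of $\Omega^k(qD)$. To turn
the theorem into a finite computation one must bound the pole orders both
of representatives and of primitives. When $D$ is smooth this was done by
Griffiths, \cite{Gri}. For a general $D$, Deligne and Dimca, \cite{DD},
bounded the order of representatives, and Dimca, \cite{Dim}, obtained the
following statement about primitives.

\smallskip\noindent
{\it There is a number $C$, depending on $D$, such that each exact $n$-form
of pole order at most $q$ has a primitive of pole order at most $q+C$.}
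\smallskip

His number $C$ comes from a resolution of the singularities of $D$. Dimca
conjectured that $C=n-1$ always works. See Lairez, \cite{La}, where the
conjecture is written $r_f\le n+1$ and is identified as the missing step
towards an efficient algorithm for the cohomology of $\P^n\setminus D$.
Our first result settles it, for forms of any degree.

\begin{thm}\label{pole}
Let $D$ be an effective divisor on a projective manifold $X$ such that
\begin{equation}\label{bott}
H^i(X,\Omega^p(jD))=0,\quad i,j\ge1,\ p\ge0,
\end{equation}
for instance any hypersurface in $\P^n$.

\smallskip\noindent
(i) Each class in $H^k(X\setminus D,\C)$ is represented by a closed form of
pole order at most $k+1$.

\smallskip\noindent
(ii) If $k,q\ge1$ and $\omega$ is a closed $k$-form of pole order at most
$q$ whose class vanishes, then $\omega=d\eta$, where $\eta$ has pole order
at most $q+k-1$.
\end{thm}

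For $\P^n$, part (i) is contained in \cite{DD}; the new statement is (ii).
It is optimal whenever $2\le k\le n$, see Proposition~\ref{sharp}.

Next we replace poles by zeros. Let $F_1,\ldots,F_m$ be polynomials in
$\C^n$, let $I$ be the ideal they generate, and let $V$ be their common
zero set. The K\"ahler forms on a singular $V$ need not compute its
cohomology. The $I$-adic completion of the de Rham complex does, by
Herrera-Lieberman, \cite{HL}, and Hartshorne, \cite{Ha}. Now one has to
know how thick a non-reduced neighborhood of $V$ is needed, and how large
the degrees must be.

For functions there is a well-developed theory of such questions. The
Brian\c con-Skoda theorem, \cite{BS}, says that the local estimate
$|\Phi|\le C|F|^{\ell+n-1}$ implies $\Phi\in I^\ell$. Huneke, \cite{Hu},
and Sznajdman, \cite{Sz}, found uniform versions on singular and on
non-reduced spaces. Global versions with degree bounds are due to
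Ein-Lazarsfeld, \cite{EL}, Hickel, \cite{Hi}, Andersson-Wulcan, \cite{AW},
and, in the non-reduced case, Andersson, \cite{A}. For the de Rham complex,
Scheiblechner, \cite{S3}, bounded the degrees of representatives when $V$
is smooth. We bound representatives as well as primitives, for every $V$.

We give $x^\beta dx_{j_1}\w\cdots\w dx_{j_k}$ the degree $|\beta|+k$. If
$\phi$ is a polynomial $k$-form and the coefficients of $d\phi$ vanish on
$V$, then integration of $\phi$ over cycles in $V$ defines a class
$[\phi]\in H^k(V,\C)$, see Section~\ref{periods}.

\begin{thm}[Main Theorem]\label{main}
Assume that $\deg F_j\le\delta$ and that $V$ is neither empty nor all of
$\C^n$. Given $\ell\ge1$, let
$$
\nu=\ell+n+1,\qquad B=\nu(2\delta)^{2n+2}.
$$

\noindent
(i) Each class in $H^k(V,\C)$ is $[\phi]$ for a polynomial $k$-form $\phi$
such that
$$
d\phi=\sum_{|\alpha|=\ell}F^\alpha\eta_\alpha,\qquad
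\deg\phi\le B,\quad \deg(F^\alpha\eta_\alpha)\le B.
$$

\noindent
(ii) If $\phi$ is a polynomial $k$-form such that
\begin{equation}\label{size}
|d\phi|\le C|F|^\nu\quad\text{locally in }\C^n
\end{equation}
and $[\phi]=0$, then there are polynomial forms $\beta$ and $\eta_\alpha$
such that
$$
\phi=d\beta+\sum_{|\alpha|=\ell}F^\alpha\eta_\alpha,\qquad
\deg\beta\le\deg\phi+B,\quad \deg(F^\alpha\eta_\alpha)\le\deg\phi+B.
$$
\end{thm}

\begin{ex}
If $k=0$, then (ii) is a membership statement of Brian\c con-Skoda type: a
polynomial that vanishes on $V$ and satisfies \eqref{size} lies in
$I^\ell$, with control of the degrees.
\end{ex}

\begin{ex}
Let $V_\ell$ be the scheme defined by $I^\ell$. If $\phi$ defines a closed
K\"ahler form on $V_{\nu+1}$, then $d\phi$ has coefficients in $I^\nu$.
Hence the image of
$$
H^k(\Omega^\bullet_{V_{\ell+n+2}})\to H^k(\Omega^\bullet_{V_\ell})
$$
is isomorphic to $H^k(V,\C)$. So a neighborhood of order $n+3$ suffices,
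whatever the singularities of $V$ are.
\end{ex}

The known general algorithms for the Betti numbers of a variety rest on
cylindrical decomposition, \cite{BPR}, or on Gr\"obner bases in the Weyl
algebra, \cite{OT,W}, and their known complexity bounds are at best doubly
exponential. Singly exponential algorithms exist for a fixed number of the
first Betti numbers, \cite{Ba}, and for smooth projective varieties,
\cite{S2}. As far as we know, the general case has remained open.

\begin{cor}\label{betti}
Let $\delta\ge2$. All Betti numbers of a subvariety of $\C^n$, given by
$m$ polynomials of degree at most $\delta$, can be computed with
$m^{O(n)}\delta^{O(n^2)}$ operations in the field of the coefficients. For
the complement of a hypersurface of degree $\delta$ in $\P^n$,
$\delta^{O(n)}$ operations suffice. The Betti numbers of an arbitrary
quasi-projective variety, given by equations and inequations with rational
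coefficients, can be computed in polynomial space.
\end{cor}

\begin{remark}
The problem is PSPACE-hard, \cite{S1}, so the last statement determines
its complexity class. Our method does not cover real semi-algebraic sets,
and we do not claim that $\nu$ or $B$ is optimal.
\end{remark}

Our proofs adapt the scheme of \cite{A} and \cite{AW}. There a size
condition, read off on a modification, ensures that an explicit current
solution has no residues. An estimate from \cite{EL} extends the size
condition to infinity, and a sequence of $\dbar$-equations on projective
space turns the current into a polynomial. We apply this scheme to the
equation $d\beta=\phi$. The Noetherian operators of \cite{A} are not
needed, since the non-reduced structure enters only through powers of $I$.

The first step is to solve the equation on a log resolution, with smooth
logarithmic forms of prescribed growth. For Theorem~\ref{pole} it then
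remains to push the solution forward as a current with values in suitable
line bundles, and to solve the $\dbar$-equations. The untwisted version of
this comparison is close to the argument in \cite{DD}. Theorem~\ref{main}
requires two more things. Since the equation is not local, we must show
that the prescribed growth at infinity does not change the cohomology. We
also need a version of the Koszul complex that is compatible with $d$.

Section~\ref{prel} contains background material, and Theorem~\ref{pole} is
proved in Section~\ref{poles}. The behaviour at infinity is studied in
Section~\ref{infty}. Theorem~\ref{main} and Corollary~\ref{betti} are
proved in Section~\ref{proof}.

\section{Preliminaries}\label{prel}

All cohomology of spaces is taken with complex coefficients.

\subsection{Sequences of $\dbar$-equations}

Let $K$ be a bounded complex of holomorphic vector bundles on a complex
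manifold $X$, whose differentials are holomorphic differential operators.
They extend to $(0,*)$-currents with values in $K$, and together with
$\dbar$ they define a total complex. We call its elements {\it $K$-valued
currents}.

\begin{lma}\label{stair}
The smooth $K$-valued forms and the $K$-valued currents have the same
cohomology. If $H^i(X,K^j)=0$ for all $i\ge1$ and all $j$, then it is also
the cohomology of the complex of holomorphic sections of $K$. The
isomorphisms are induced by the inclusions.
\end{lma}

\begin{proof}
By Dolbeault's theorem the inclusions induce isomorphisms on the
$\dbar$-cohomology of each $K^j$. The double complexes are bounded, so
they induce isomorphisms on the total cohomology.
\end{proof}

If $D$ is a divisor with local equation $f$, then a current with values in
$\Ok(jD)$ is locally a symbol $f^{-j}T$, where $T$ is a current. The
operator $\partial\colon\Omega^p(jD)\to\Omega^{p+1}((j+1)D)$ acts on such
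currents by
$$
\partial(f^{-j}T)=f^{-j-1}(f\,\partial T-j\,df\w T).
$$
Let $\pi\colon Y\to X$ be a smooth modification. If $\gamma$ is a smooth
form on $Y$ with values in $\Ok(j\pi^*D)$, we let
$\pi_*\gamma=f^{-j}\pi_*(\pi^*f^j\cdot\gamma)$. This operation preserves
bidegrees. It commutes with $\partial$, with $\dbar$, and with
multiplication by holomorphic forms from $X$ with values in powers of
$\Ok(D)$. Moreover, $\pi_*\pi^*$ is the identity on smooth forms.

\subsection{Logarithmic forms}

Let $E=\sum E_j$ be a reduced divisor with simple normal crossings on a
complex manifold $Y$, and let $\Delta=\sum c_jE_j$, $c_j\in\mathbb Z$. We
let $\L(\Delta)$ be the sheaf of smooth $(0,*)$-forms with values in
$\Omega^*(\log E)\otimes\Ok(\Delta)$, considered as forms on $Y\setminus E$.
It is closed under $d$, and
$\L(\Delta)\w\L(\Delta')\subset\L(\Delta+\Delta')$. Let $E^-$ be the union
of the $E_j$ with $c_j<0$, and $E^+$ the union of the others. The next
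lemma is standard, cf.\ \cite[Ch.~II.3]{Del} and \cite[\S2]{EV}.

\begin{lma}\label{log}
Restriction to $Y\setminus E^+$, followed by integration over relative
cycles, gives an isomorphism
$$
H^k\big(\Gamma(Y,\L(\Delta)),d\big)\simeq
H^k(Y\setminus E^+,\,E^-\setminus E^+).
$$
If $E^+$ is empty, then each class is represented by a form that vanishes
near $E$.
\end{lma}

\begin{proof}
By the Dolbeault lemma, the stalk cohomology of $\L(\Delta)$ is that of
the holomorphic complex $\Omega^\bullet(\log E)(\Delta)$. Choose
coordinates at a point $y$ in which the components through $y$ are
$\{y_j=0\}$, and expand sections in Laurent series with respect to the
frame built from the $dy_j/y_j$ and the remaining differentials. The Lie
derivative along $y_j\partial/\partial y_j$ is null-homotopic, and it
multiplies each term by its exponent of $y_j$. If $c_j<0$, all these
exponents are positive, so the stalk is acyclic. If all $c_j\ge0$ at $y$,
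the same homotopies and the Poincar\'e lemma show that the stalk
cohomology is the exterior algebra on the $dy_j/y_j$.

On $Y\setminus E^+$ the sections of $\L(\Delta)$ are smooth forms whose
pullbacks to the components of $E^-$ vanish. By the computation above, the
inclusion of the forms that vanish near $E^-$ is a quasi-isomorphism
there, and these forms compute the relative cohomology. If $U$ is a small
polydisc centered at $y$, then the cohomology of $U\setminus E^+$ relative
to $E^-$ vanishes when $y\in E^-$, and otherwise it is the exterior algebra
on the $dy_j/y_j$. Thus the restriction mapping from $\L(\Delta)$ to the
direct image of its restriction to $Y\setminus E^+$ is a quasi-isomorphism.
All the sheaves are fine, so the lemma follows.
\end{proof}

\subsection{A resolution of $V$}\label{periods}

Let $F_j$ and $V$ be as in Theorem~\ref{main}, and let $H_\infty$ be the
hyperplane at infinity in $\P^n$. The $\delta$-homogenizations of the $F_j$
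generate an ideal sheaf $\mathcal J$. By Hironaka's theorem there is a
smooth modification $\pi\colon Y\to\P^n$, biholomorphic over
$\C^n\setminus V$, such that $\mathcal J\Ok_Y=\Ok(-G)$ and such that the
support $E$ of $G+H$, where $H=\pi^*H_\infty$, has simple normal
crossings. We let
$$
Z=G-\delta H,\qquad Y_0=\pi^{-1}(\C^n).
$$
If $y^Z$ and $y^H$ are local monomial equations for these divisors, then
\begin{equation}\label{mono}
|F|\sim|y^Z|,\qquad 1+|x|\sim|y^H|^{-1}.
\end{equation}
In particular, $dx_j$ is a section of $\L(H)$.

Since $\pi$ is proper, and a homeomorphism over $\C^n\setminus V$, the
pairs $(Y_0,\pi^{-1}V)$ and $(\C^n,V)$ have the same homology and
cohomology. Hence relative cycles of $(\C^n,V)$ can be represented by
smooth chains, and so can the cycles in $V$. A closed smooth form $\omega$
whose coefficients vanish on $V$ therefore has a class
$[\omega]\in H^*(\C^n,V)$, defined by integration. It is zero if $\omega$
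has a smooth primitive whose coefficients vanish on $V$. If $\omega=d\phi$,
then $[\phi]\in H^*(V)$ is defined in the same way, and by Stokes' theorem
$[\omega]$ is the coboundary of $[\phi]$.

\subsection{The size condition at infinity}

The following lemma is from \cite{EL,Hi}; we use it as in
\cite[Section~5.3]{A}.

\begin{lma}\label{EL}
If $\Phi$ is a polynomial and $|\Phi|\le C|F|^\nu$ locally in $\C^n$, then
$|\Phi|\le C|F|^\nu(1+|x|)^{\deg\Phi+\nu\delta^n}$ in all of $\C^n$.
\end{lma}

\begin{proof}
Let $\sum r_jW_j$ be the exceptional divisor of the normalized blow-up of
$\mathcal J$. The geometric estimate in \cite{EL} gives $r_j\le\delta^n$.
The homogenization of $\Phi$ of degree $\deg\Phi+\nu\delta^n$ vanishes to
order at least $\nu r_j$ on each $W_j$. This follows from the hypothesis if
$W_j$ does not lie over $H_\infty$, and from the factor $x_0^{\nu\delta^n}$
otherwise. Thus its norm is bounded by a constant times the $\nu$th power
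of the norm of the homogenized tuple $F$.
\end{proof}

\section{Poles along a hypersurface}\label{poles}

\begin{proof}[Proof of Theorem~\ref{pole}]
Let $\pi\colon Y\to X$ be a log resolution of $D$ that is biholomorphic
over $X\setminus D$. Let $D'=\pi^*D$ and let $E$ be its support. For
$q\ge1$ consider the complex
$$
P_q\colon\quad \Ok(qD)\stackrel{d}{\to}\Omega^1((q+1)D)
\stackrel{d}{\to}\Omega^2((q+2)D)\stackrel{d}{\to}\cdots
$$
on $X$. Since $E\le D'$ we have
\begin{equation}\label{incl}
\Omega_Y^p(\log E)(qD')\subset\Omega_Y^p((q+p)D'),\qquad p\ge0;
\end{equation}
notice that there are no logarithmic poles when $p=0$. Hence $\pi_*$ is a
mapping of complexes from $\Gamma(Y,\L(qD'))$ to the $P_q$-valued currents.
By Lemma~\ref{log} the first complex computes $H^*(X\setminus D)$. By
\eqref{bott} and Lemma~\ref{stair}, the second one has the same cohomology
as $\Gamma(X,P_q)$.

To prove (i), represent the class by a closed section $\gamma$ of $\L(D')$.
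Then $\pi_*\gamma$ is cohomologous to a closed holomorphic section of
$\Omega^k((k+1)D)$, and over $X\setminus D$ this section has the same class
as $\gamma$.

In (ii), $\pi^*\omega$ is a closed section of $\L(qD')$ with vanishing
class, so $\pi^*\omega=d\gamma$ for a section $\gamma$ of $\L(qD')$. It
follows that $\omega$, regarded as a section of $P_q^k$, is the total
differential of the $P_q$-valued current $\pi_*\gamma$. By
Lemma~\ref{stair}, $\omega=d\eta$ for a holomorphic section $\eta$ of
$P_q^{k-1}=\Omega^{k-1}((q+k-1)D)$.
\end{proof}

The sharpness of the theorem reflects the sharpness of the
Brian\c con-Skoda theorem for Jacobian ideals.

\begin{prop}\label{sharp}
Let $2\le k\le n$. There is a hypersurface in $\P^n$ such that, for each
large $q$, some exact $k$-form of pole order at most $q$ has no primitive
of pole order at most $q+k-2$.
\end{prop}

\begin{proof}
We may assume that $k=n$. Indeed, an example on $\P^k$ can be pulled back
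under a linear projection from $\P^n$, and a primitive of the pullback can
be restricted to $\P^k$.

Let $s=3n-1$ and $M=(x_1\cdots x_n)^3$, and consider the classical example
$g=M+\sum x_j^s$, cf.\ \cite{BS}. Let $J$ be the Jacobian ideal of $g$ in
the local ring at $0$, whose maximal ideal we denote by $\m$. The initial
forms $sx_j^{s-1}$ of the generators of $J$ form a regular sequence. Hence
$\m^N\subset J$ for some $N\ge2s$, and $M^{n-1}=\prod x_j^{s-2}$ is not in
$J$. Since $x_j\partial g/\partial x_j=3M+sx_j^s$, we have
$g\equiv-M/s$ modulo $J$. Thus $g^{n-1}\notin J$.

Let $T_l\beta=dg\w\beta-g\,d\beta/l$, so that
$d(\beta/g^l)=-l\,T_l\beta/g^{l+1}$. For $l\ge2$ we get a complex of finite
dimensional spaces
$$
\Omega^{n-2}/\m^{N-2s+2}\Omega^{n-2}\xrightarrow{T_{l-1}}
\Omega^{n-1}/\m^{N-s+1}\Omega^{n-1}\xrightarrow{T_l}\Omega^n/\m^N\Omega^n.
$$
When $l\to\infty$ it tends to the complex defined by $dg\,\w$. The limit is
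exact in the middle, since its associated graded complex is a truncated
Koszul complex of the $x_j^{s-1}$. By lower semicontinuity of the two
ranks, $T_l$ has the same rank as its limit when $l$ is large. The image of
$T_l$ therefore tends to $J\Omega^n/\m^N\Omega^n$, and so it does not
contain $g^{n-1}dx$ for large $l$.

Let $D$ be defined by the homogenization of $g$, and let $q\ge n+1$. The
form $g^{-q}dx$ has pole order at most $q$. By Theorem~\ref{pole}~(i) it
has the same class as a form $ug^{-n-1}dx$ of pole order at most $n+1$. Let
$\omega$ be the difference of the two. If $\omega=d(\beta/g^l)$ with
$l=q+n-2$ and $\beta$ holomorphic at $0$, then
$$
-l\,T_l\beta=g^{n-1}(1-ug^{q-n-1})dx.
$$
For large $q$ the right hand side is $g^{n-1}dx$ modulo $\m^N$, which is a
contradiction.
\end{proof}

\section{Neighborhoods of $V$ at infinity}\label{infty}

We return to the notation of Section~\ref{periods} and let
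$$
\kappa=(2\delta)^{2n+1}.
$$
Our aim is to show that $\L(aH-bZ)$ computes the cohomology of $(\C^n,V)$
as soon as $a\ge\kappa b$. The point is that this bound does not depend on
the resolution. We begin with a quantitative version at infinity of the
usual construction of algebraic neighborhoods, cf.\ \cite{Du}. Let
$\rho=|F|^2=\sum|F_j|^2$ and $r=|x|^2$.

\begin{lma}\label{tube}
There is a number $r_1$ such that if $\tau\ge\kappa$ and
$\psi=\rho\cdot\max(r,r_1)^\tau$, then $H^*(\{\psi<\epsilon\})\to H^*(V)$
is an isomorphism for all small $\epsilon>0$.
\end{lma}

\begin{proof}
The set where $d\rho\w dr=0$ is defined in $\mathbb R^{2n}$ by polynomials
of degree at most $2\delta$. By the B\'ezout inequality, \cite{He}, the
degrees of the irreducible components of their zero set in $\C^{2n}$ add up
to at most $(2\delta)^{2n}$. The mapping $(r,\rho)$ has rank at most one on
each component. The image of a component is therefore a point, or is dense
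in a curve whose degree is at most $2\delta$ times the degree of the
component. Hence the critical values of $(r,\rho)$ are zeros of a nonzero
polynomial of degree at most $\kappa$. Write this polynomial as
$$
\rho^j\big(p_0(r)+\rho\,p_1(r,\rho)\big),\qquad p_0\neq0.
$$
At a zero with $0<\rho\le1$ and $r$ large we get $\rho\ge cr^{1-\kappa}$,
where $c>0$. So there is $r_0\ge1$ such that $d\rho\w dr\ne0$ when
$r\ge r_0$ and $0<\rho<r^{-\kappa}$. Let $r_1=r_0+1$.

The polynomial $\rho$ has finitely many critical values. Take
$\epsilon\le1$ smaller than all the positive ones, and let
$T=\{\psi<\epsilon\}$. By a partition of unity we find a smooth vector
field $\xi$ on $T\setminus V$ such that $\xi\rho=-\rho$ everywhere and
$\xi r=0$ where $r\ge r_1$. Its flow $\varphi_t$ preserves $\max(r,r_1)$
and multiplies $\rho$ by $e^{-t}$, so it is defined on $T\setminus V$ for
all $t\ge0$.

Let $h$ be a positive continuous function, constant on $[0,r_1]$, such that
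$h(r)\le\epsilon\max(r,r_1)^{-\tau}$, and let $T_h=\{\rho<h(r)\}$. The
function
$$
t(x)=\max\big(0,\log(2\rho/h(r))\big)
$$
vanishes near $V$. Thus $x\mapsto\varphi_{st(x)}(x)$, $0\le s\le1$, is a
continuous deformation of $T$ into $T_h$ that maps $T_h$ into itself, and
so $T_h\subset T$ is a homotopy equivalence. The sets $T_h$ form a basis of
neighborhoods of $V$. Hence $H^*(T)=\varinjlim H^*(T_h)=H^*(V)$.
\end{proof}

\begin{prop}\label{slope}
Let $a,b$ be integers such that $b\ge1$ and $a\ge\kappa b$, and let
$\Delta=aH-bZ$. Then restriction to $Y_0$ induces an isomorphism
$$
H^k\big(\Gamma(Y,\L(\Delta))\big)\simeq
H^k\big(\Gamma(Y_0,\L(\Delta))\big)\simeq H^k(\C^n,V).
$$
\end{prop}

\begin{proof}
On $Y_0$ we have $\Delta=-bG$, so the second isomorphism follows from
Lemma~\ref{log}. Write $\Delta=\sum c_jE_j$, and let $Y'=Y\setminus E^+$
and $A=E^-\cap Y'$. Each $E_j$ that meets $Y_0$ is contained in $E^-$.
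Therefore
$$
Y_0\subset Y',\qquad Y'\setminus Y_0\subset A,\qquad A\cap Y_0=\pi^{-1}V.
$$
By Lemma~\ref{log} we must prove that $H^*(Y',A)\to H^*(Y_0,\pi^{-1}V)$ is
an isomorphism.

Let $\psi$ be as in Lemma~\ref{tube}, with $\tau=a/b$. By \eqref{mono},
locally on $Y$,
\begin{equation}\label{psi}
\psi^b\sim\prod|y_j|^{-2c_j}.
\end{equation}
Thus $\psi$ extends to a continuous function on $Y'$ with zero set $A$. Let
$W_\epsilon=\{\psi<\epsilon\}\subset Y'$. We claim that
\begin{equation}\label{lim}
\varinjlim_{\epsilon\to0}H^*(W_\epsilon)\simeq H^*(A).
\end{equation}
Since $Y$ is compact, its sheaf cohomology commutes with direct limits. In
view of the Leray spectral sequences for the inclusions of $W_\epsilon$ and
$A$ in $Y$, it is enough to verify that
$$
\varinjlim H^*(U\cap W_\epsilon)\to\varinjlim H^*(U\cap A)
$$
is an isomorphism at each point $y\in Y$, where $\epsilon\to0$ and $U$ runs
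through the polydiscs centered at $y$. In this limit we may replace
$\psi^b$ by the right hand side of \eqref{psi}. If no $c_j$ is negative at
$y$, then both sets are eventually empty. Otherwise, we multiply all the
$y_j$ with $c_j<0$ by a real parameter that goes from $1$ to $0$. This
retracts both sets onto the part of $U\cap Y'$ where all these $y_j$
vanish. Thus \eqref{lim} holds.

Consequently $H^*(Y',A)$ is the direct limit of $H^*(Y',W_\epsilon)$.
Excising first the closed set $Y'\setminus Y_0$, and then $\pi^{-1}V$ and
$V$, we get
$$
H^*(Y',W_\epsilon)\simeq H^*(Y_0,W_\epsilon\cap Y_0)\simeq
H^*(\C^n,\{\psi<\epsilon\}).
$$
For small $\epsilon$ the last space is $H^*(\C^n,V)=H^*(Y_0,\pi^{-1}V)$, by
Lemma~\ref{tube}. All the mappings are induced by inclusions and by $\pi$,
so the proposition follows.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

Fix an integer $a\ge\kappa\nu$ and let
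$$
\Delta=aH-\nu Z,\qquad N=\nu-1=\ell+n.
$$
If we merely push forward a section of $\L(\Delta)$ and solve
$\dbar$-equations, then the vanishing along $V$ is lost. To keep it we
first multiply by a form of Bochner-Martinelli type.

\subsection{The complex $K_s$}

We adjoin to the algebra of differential forms odd variables
$e_1,\ldots,e_m$ of degree $-1$ and even variables $t_1,\ldots,t_m$ of
degree $0$. Let $\nabla$ be the antiderivation that equals $d$ on forms and
satisfies
$$
\nabla e_j=F_j-t_j,\qquad \nabla t_j=dF_j.
$$
Then $\nabla^2=0$. The algebra homomorphism $\ev$, given by $e_j\mapsto0$
and $t_j\mapsto F_j$, satisfies $\ev\circ\nabla=d\circ\ev$. Up to notation
this is the de Rham complex of the Koszul algebra of $F$, known from
derived de Rham cohomology, cf.\ \cite{Bh}.

For an integer $s$, consider the vector bundle
$$
K_s=\bigoplus\Omega^p(wH_\infty)\,t^\alpha e_J,\qquad
w=a+\delta+1+p+\delta(N-|\alpha|-|J|),
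$$
on $\P^n$, where the sum runs over all $p,\alpha,J$ such that
\begin{equation}\label{range}
|\alpha|+|J|\le N,\qquad |\alpha|+p\ge s.
\end{equation}
No term in $\nabla$ increases $|\alpha|+|J|$ or decreases $|\alpha|+p$.
Moreover, $F_j$ and $dF_j$ are sections of $\Ok(\delta H_\infty)$ and
$\Omega^1((\delta+1)H_\infty)$. It follows that $\nabla$ makes $K_s$ into a
complex as in Lemma~\ref{stair}, graded by $p-|J|$, and that
$K_{s+1}\subset K_s$. The total differential on $K_s$-valued currents is
again denoted by $\nabla$. Since $w\ge1$, Bott's theorem shows that the
summands have no higher cohomology.

\begin{lma}\label{deg}
If $\eta$ is a global holomorphic section of $K_{\ell+j}$ of degree $j$,
then
$$
\ev\,\eta=\sum_{|\alpha|=\ell}F^\alpha\eta_\alpha,\qquad
\deg(F^\alpha\eta_\alpha)\le a+\nu(\delta+1),
$$
where the $\eta_\alpha$ are polynomial $j$-forms.
\end{lma}

\begin{proof}
Only terms with $J=\emptyset$ contribute. For them $p=j$, so
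$|\alpha|\ge\ell$ by \eqref{range}. A section of $\Omega^p(wH_\infty)$ is a
polynomial form of degree at most $w$. Thus each term has degree at most
$w+\delta|\alpha|=a+1+p+\delta\nu$, and $1+p\le\nu$. Finally we absorb the
superfluous factors $F_i$ into the cofactors.
\end{proof}

\subsection{The form $\theta$}

In $\C^n\setminus V$ let $\sigma_j=\bar F_j/|F|^2$ and
$$
\theta=1-\nabla\sum_j\sigma_je_j=\sum_j\sigma_jt_j-\sum_jd\sigma_j\w e_j.
$$
This form has degree $0$, and
\begin{equation}\label{theta}
\nabla\theta=0,\qquad \ev\,\theta=1.
\end{equation}
The next lemma plays the role of the Brian\c con-Skoda theorem. For related
$\Ok$-linear constructions, see \cite{A2} and \cite{MMRS}.

\begin{lma}\label{push}
If $\gamma$ is a section of $\L(\Delta)$ of degree $j$, over $Y$ or over
$Y_0$, then $\pi_*(\theta^N\w\gamma)$ is a $K_{\ell+j}$-valued current of
degree $j$, and
\begin{equation}\label{chain}
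\nabla\pi_*(\theta^N\w\gamma)=\pi_*(\theta^N\w d\gamma).
\end{equation}
\end{lma}

\begin{proof}
Locally on $Y$ we have $F=y^ZF'$, where $F'$ is a nonvanishing holomorphic
tuple. Hence the $\sigma_i$ and $d\sigma_i$ are sections of $\L(Z)$. The
coefficients of $\theta^N\w\gamma$ are therefore sections of
$$
\L(\Delta+NZ)=\L\big((a+\delta)H-G\big).
$$
Since $E\le G+H$, they are smooth forms on all of $Y$ with values in
$\Ok((a+\delta+1)H)$, and so also with values in $\Ok(wH)$.

In each term we have $|\alpha|+|J|=N$. If its coefficient has bidegree
$(p,i)$, then $p+i=j+|J|$, and thus
$$
|\alpha|+p=N+j-i\ge N+j-n=\ell+j.
$$
This proves the first statement. By \eqref{theta},
$\nabla(\theta^N\w\gamma)=\theta^N\w d\gamma$ outside $E$. Both sides are
smooth forms with values in the line bundles $\Ok(wH)$, so the equality
holds across $E$. Since $\pi_*$ commutes with $\nabla$, we get
\eqref{chain}.
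\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

We will use that a closed polynomial form of positive form degree has a
polynomial primitive of no larger degree, and that
$\kappa+\delta+1\le(2\delta)^{2n+2}$.

We begin with (ii). Let $a=\deg\phi+\kappa\nu$. Apply Lemma~\ref{EL} to the
coefficients of $d\phi$. In view of \eqref{mono}, and since the $dx_j$ are
sections of $\L(H)$, we find that $\pi^*d\phi$ is a global section of
$\L(\Delta)$. Its class in $H^{k+1}(\C^n,V)$ is the coboundary of
$[\phi]=0$. By Proposition~\ref{slope},
$$
\pi^*d\phi=d\gamma
$$
for a global section $\gamma$ of $\L(\Delta)$ of degree $k$.

The summands of $K_{\ell+k}$ with $p>k$ form a subcomplex. Let $K'$ be the
quotient. Since $d\gamma$ has bidegree $(k+1,0)$, \eqref{chain} shows that
$\pi_*(\theta^N\w\gamma)$ is closed as a $K'$-valued current. By
Lemma~\ref{stair} there are a global holomorphic section $\eta$ of
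$K_{\ell+k}$ of degree $k$, and a $K_{\ell+k}$-valued current $\Xi$, such
that
$$
\pi_*(\theta^N\w\gamma)=\eta+\nabla\Xi
$$
modulo terms with $p>k$. We restrict to $\C^n\setminus V$ and apply $\ev$.
The omitted terms are mapped to currents of total degree $k$ with $p>k$,
that is, to zero. Hence
$$
\gamma=\ev\,\eta+d\,\ev\,\Xi,
$$
and so $d\phi=d\,\ev\,\eta$ in $\C^n\setminus V$. Thus $\phi-\ev\,\eta$ is
a closed polynomial form. By Lemma~\ref{deg} it has degree at most
$\deg\phi+B$. If $k\ge1$, it equals $d\beta$ with $\deg\beta\le\deg\phi+B$.
If $k=0$, it is a constant that vanishes on $V$, hence zero. This proves
(ii).

\smallskip
For (i) let $a=\kappa\nu$. Take $c\in H^k(V)$ and let
$c'\in H^{k+1}(\C^n,V)$ be its coboundary. By Proposition~\ref{slope}, $c'$
is represented by a closed global section $\gamma$ of $\L(\Delta)$ of
degree $k+1$. By Lemmas~\ref{push} and \ref{stair},
\begin{equation}\label{rep}
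\pi_*(\theta^N\w\gamma)=\eta+\nabla\Xi,
\end{equation}
where $\eta$ is a closed holomorphic section of $K_{\ell+k+1}$ and $\Xi$ is
a current with values in the same complex. Then $\omega=\ev\,\eta$ is a
closed polynomial form, and by Lemma~\ref{deg} it has a representation
$\sum F^\alpha\eta_\alpha$ with terms of degree at most $B$.

We claim that $[\omega]=c'$. By Lemma~\ref{log}, over $Y_0$ we can write
$\gamma=\gamma_0+d\gamma_1$, where $\gamma_0$ vanishes near $\pi^{-1}V$ and
$\gamma_1$ is a section of $\L(\Delta)$. We regard $\gamma_0$ as a smooth
form on $\C^n$ that vanishes near $V$; its class is $c'$. By \eqref{rep}
and Lemma~\ref{push}, the smooth form $\eta-\theta^N\w\gamma_0$ is exact as
a $K_{\ell+k}$-valued current over $\C^n$. By the first part of
Lemma~\ref{stair} it equals $\nabla\Xi'$, where $\Xi'$ is a {\it smooth}
$K_{\ell+k}$-valued form of degree $k$ on $\C^n$. Thus
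$$
\omega-\gamma_0=d\,\ev\,\Xi'.
$$
In each term of $\Xi'$ with $J=\emptyset$ we have $p\le k$, and hence
$|\alpha|\ge\ell\ge1$. So the coefficients of $\ev\,\Xi'$ vanish on $V$,
and the claim follows.

Write $\omega=d\phi$ with $\deg\phi\le B$. Then $[\phi]$ and $c$ have the
same coboundary. Thus they are equal if $k\ge1$, and if $k=0$ they are
equal after we add a constant to $\phi$. This proves (i). \qed

\subsection{Proof of Corollary~\ref{betti}}

We may assume that the $F_j$ are not all zero. Let
$$
B_1=(2n+3)(2\delta)^{2n+2},\qquad B_2=B_1+(n+2)(2\delta)^{2n+2}.
$$
Let $\mathcal Z$ be the space of $k$-forms $\phi$ of degree at most $B_1$
such that $d\phi=\sum_{|\alpha|=n+2}F^\alpha\eta_\alpha$ with
$\deg\eta_\alpha\le B_1$. Let $\mathcal B$ be the space of all $k$-forms
$d\beta+\sum F_j\eta_j$, where $\beta$ and the $\eta_j$ have degree at most
$B_2$. The mapping $\phi\mapsto[\phi]$ from $\mathcal Z$ to $H^k(V)$ is
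surjective by Theorem~\ref{main}~(i) with $\ell=n+2$. Its kernel is
$\mathcal Z\cap\mathcal B$, by part (ii) with $\ell=1$. Thus
$$
\dim H^k(V)=\dim\mathcal Z-\dim(\mathcal Z\cap\mathcal B).
$$
This also holds if $V$ is empty. In that case $1=\sum F_jQ_j$ with
$\deg Q_j\le\max(3,\delta)^n$, by \cite{Ko}, and so
$\mathcal Z\subset\mathcal B$.

There are $m^{O(n)}$ multiindices $\alpha$, and at most
$2^n\binom{B_2+n}{n}=\delta^{O(n^2)}$ monomial forms of degree at most
$B_2$. So the two dimensions are determined by the ranks of a fixed number
of explicit matrices of size $m^{O(n)}\delta^{O(n^2)}$. Their entries are
integers or coefficients of the products $F^\alpha$. This proves the first
statement.

If $D\subset\P^n$ is a hypersurface of degree $\delta$ and $k\ge1$, then by
Theorem~\ref{pole}, $H^k(\P^n\setminus D)$ is the space of closed sections
of $\Omega^k((k+1)D)$ modulo those that are differentials of sections of
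$\Omega^{k-1}(2kD)$. These are spaces of homogeneous forms on $\C^{n+1}$ of
degree $O(n\delta)$, so they have dimension $\delta^{O(n)}$. This proves
the second statement.

The rank of a rational matrix can be computed by uniform circuits of
polylogarithmic depth, \cite{Mu}, and hence in polylogarithmic space,
\cite{Bo}. Our matrices have exponential size and their entries are
computable in polynomial space, so the last statement follows for affine
varieties. For the general case we use Jouanolou's trick. Let
$S\subset\P^n$ be the set where all the forms $f_i$ vanish but not all the
forms $g_j$. Consider the affine variety of pairs $(Q,y)$, where $Q$ is an
$(n+1)\times(n+1)$ matrix of rank one and trace one, with columns $Q_c$,
such that
$$
f_i(Q_c)=0\ \text{ for all } i,c,\qquad \sum_{j,c}y_{jc}\,g_j(Q_c)=1.
$$
The mapping that sends $(Q,y)$ to the image of $Q$ is a composition of two
bundles of affine spaces over $S$, hence a homotopy equivalence. The number
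of variables and equations is polynomial in the size of the input, so the
affine case applies. \qed

\begin{thebibliography}{99}

\bibitem{A2} {\sc M. Andersson}: {\it Explicit versions of the
Brian\c con-Skoda theorem with variations}, Michigan Math. J. 54 (2006).

\bibitem{A} {\sc M. Andersson}: {\it A global
Brian\c con-Skoda-Huneke-Sznajdman theorem}, Math. Scand. 122 (2018).

\bibitem{AW} {\sc M. Andersson, E. Wulcan}: {\it Global effective versions
of the Brian\c con-Skoda-Huneke theorem}, Invent. Math. 200 (2015).

\bibitem{Ba} {\sc S. Basu}: {\it Computing the first few Betti numbers of
semi-algebraic sets in single exponential time}, J. Symbolic Comput. 41
(2006).

\bibitem{BPR} {\sc S. Basu, R. Pollack, M.-F. Roy}: {\it Algorithms in real
algebraic geometry}, 2nd ed., Springer, 2006.

\bibitem{Bh} {\sc B. Bhatt}: {\it Completions and derived de Rham
cohomology}, arXiv:1207.6193.

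\bibitem{Bo} {\sc A. Borodin}: {\it On relating time and space to size and
depth}, SIAM J. Comput. 6 (1977).

\bibitem{BS} {\sc J. Brian\c con, H. Skoda}: {\it Sur la cl\^oture
int\'egrale d'un id\'eal de germes de fonctions holomorphes en un point de
$\C^n$}, C. R. Acad. Sci. Paris S\'er. A 278 (1974).

\bibitem{Del} {\sc P. Deligne}: {\it \'Equations diff\'erentielles \`a
points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DD} {\sc P. Deligne, A. Dimca}: {\it Filtrations de Hodge et par
l'ordre du p\^ole pour les hypersurfaces singuli\`eres}, Ann. Sci. \'Ecole
Norm. Sup. 23 (1990).

\bibitem{Dim} {\sc A. Dimca}: {\it On the de Rham cohomology of a
hypersurface complement}, Amer. J. Math. 113 (1991).

\bibitem{Du} {\sc A. Durfee}: {\it Neighborhoods of algebraic sets}, Trans.
Amer. Math. Soc. 276 (1983).

\bibitem{EL} {\sc L. Ein, R. Lazarsfeld}: {\it A geometric effective
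Nullstellensatz}, Invent. Math. 137 (1999).

\bibitem{EV} {\sc H. Esnault, E. Viehweg}: {\it Lectures on vanishing
theorems}, Birkh\"auser, 1992.

\bibitem{Gri} {\sc P. Griffiths}: {\it On the periods of certain rational
integrals I, II}, Ann. of Math. 90 (1969).

\bibitem{Gro} {\sc A. Grothendieck}: {\it On the de Rham cohomology of
algebraic varieties}, Publ. Math. IH\'ES 29 (1966).

\bibitem{Ha} {\sc R. Hartshorne}: {\it On the de Rham cohomology of
algebraic varieties}, Publ. Math. IH\'ES 45 (1975).

\bibitem{He} {\sc J. Heintz}: {\it Definability and fast quantifier
elimination in algebraically closed fields}, Theoret. Comput. Sci. 24
(1983).

\bibitem{HL} {\sc M. Herrera, D. Lieberman}: {\it Duality and the de Rham
cohomology of infinitesimal neighborhoods}, Invent. Math. 13 (1971).

\bibitem{Hi} {\sc M. Hickel}: {\it Solution d'une conjecture de
C.~Berenstein--A.~Yger et invariants de contact \`a l'infini}, Ann. Inst.
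Fourier 51 (2001).

\bibitem{Hu} {\sc C. Huneke}: {\it Uniform bounds in Noetherian rings},
Invent. Math. 107 (1992).

\bibitem{Ko} {\sc J. Koll\'ar}: {\it Sharp effective Nullstellensatz}, J.
Amer. Math. Soc. 1 (1988).

\bibitem{La} {\sc P. Lairez}: {\it Computing periods of rational
integrals}, Math. Comp. 85 (2016).

\bibitem{MMRS} {\sc L. Ma, P. McDonald, R. R.G., K. Schwede}: {\it The
Brian\c con-Skoda theorem for pseudo-rational and Du Bois singularities and
uniformity in excellent rings}, arXiv:2510.11540.

\bibitem{Mu} {\sc K. Mulmuley}: {\it A fast parallel algorithm to compute
the rank of a matrix over an arbitrary field}, Combinatorica 7 (1987).

\bibitem{OT} {\sc T. Oaku, N. Takayama}: {\it An algorithm for de Rham
cohomology groups of the complement of an affine variety via $D$-module
computation}, J. Pure Appl. Algebra 139 (1999).

\bibitem{S1} {\sc P. Scheiblechner}: {\it On the complexity of deciding
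connectedness and computing Betti numbers of a complex algebraic variety},
J. Complexity 23 (2007).

\bibitem{S2} {\sc P. Scheiblechner}: {\it Castelnuovo-Mumford regularity
and computing the de Rham cohomology of smooth projective varieties},
Found. Comput. Math. 12 (2012).

\bibitem{S3} {\sc P. Scheiblechner}: {\it Effective de Rham cohomology --
the general case}, Commun. Contemp. Math. 21 (2019).

\bibitem{Sz} {\sc J. Sznajdman}: {\it A Brian\c con-Skoda type result for a
non-reduced analytic space}, J. Reine Angew. Math. 742 (2018).

\bibitem{W} {\sc U. Walther}: {\it Algorithmic determination of the
rational cohomology of complex varieties via differential forms}, Contemp.
Math. 286 (2001).

\end{thebibliography}

\end{document}
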